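# Convergence of connections for the Vafa–Witten equations on Kähler manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a compactness theorem for the Vafa–Witten equations on a compact Kähler manifold, in every rank and dimension and with no hypothesis on the spectral covers. Even when the Higgs fields diverge, a subsequence of the connections converges smoothly outside a proper analytic subset and a closed set of real codimension at least four. The main new estimate is an $L^1$ bound for $[\phi,\phi^*]$ that is independent of the solution. When the limiting spectral cover is smooth and connected, we exclude bubbling and identify the limit. The estimates and the compactness theorem also hold for the Hitchin and Hitchin–Simpson equations.

## 1. Introduction

Let $(X,\omega)$ be a compact connected Kähler manifold of dimension $n$, and let $V$ be a Hermitian holomorphic bundle of rank $m$. A *Higgs bundle* is a holomorphic bundle $E$ of rank $r\ge2$ with a section $\phi\in H^0(\operatorname{End}E\otimes V)$ whose components $\phi_1,\dots,\phi_m$ in a local unitary frame of $V$ commute. A *solution* is a Higgs bundle with a Hermitian metric $H$ such that
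$$\sqrt{-1}\Lambda F_H+\mu(\phi)=\gamma\,\mathrm{Id},\qquad \mu(\phi)=\sum_a[\phi_a,\phi_a^*].\tag{1.1}$$
The constant $\gamma$ is determined by the slope of $E$. For $V=K_X$ these are the Vafa–Witten equations, and for $V=\Omega^1_X$ the Hitchin–Simpson equations. For $n=1$ both are Hitchin's equations.

The moduli space is noncompact because $\|\phi\|_{L^2}$ can diverge. The question addressed here is what then happens to the connection.

### Previous results

If the Higgs fields are bounded, Uhlenbeck compactness applies [Ma, C].

For unbounded $SU(2)$ or $SO(3)$ solutions on a four-manifold, Taubes [T1] proved that the renormalized Higgs fields subconverge to a $\mathbb Z/2$ harmonic 2-form. He stresses that his theorem makes no claim about convergence of the connections, and that he knows no local curvature bounds [T1, Remark 2 and §1a]. Parker [P, Remark 1.5] records that convergence of the connections is not expected.

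On Kähler surfaces, Tanaka [Ta] showed that Taubes' singular set is analytic. Chen [C] extended the convergence of the renormalized Higgs fields to Kähler manifolds and higher rank, assuming that the limit has generically distinct eigenvalues. He does not obtain convergence of the connections when the Higgs fields diverge.

For the Hitchin–Simpson equations, S. He [He] proved convergence of the connections under the same assumption on the eigenvalues. There Chern–Weil theory bounds $F+[\phi,\phi^*]$ in $L^2$. For the Vafa–Witten equations the corresponding identity gives only $\|F\|_{L^2}\le C(1+\|\phi\|_{L^2})$. On Riemann surfaces, Sagman and Smillie [SS] removed the assumption on the eigenvalues for rays $(E,t\phi)$. Limits along rays on Riemann surfaces were identified, in increasing generality, in [MSWW, Mo, F, MS].

### New results

Let $\lambda_1,\dots,\lambda_r\in V_x$ be the joint eigenvalues of $\phi(x)$. Define
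$$\delta=\prod_{j,k=1}^r(1,\lambda_j-\lambda_k)\in H^0\big(\operatorname{Sym}^{r^2}(\mathcal O\oplus V)\big),\qquad \hat\delta=\delta/\sup_X|\delta|.$$
This is the characteristic polynomial of $\operatorname{ad}\phi$. Unlike the discriminant, it is never identically zero. Let $\kappa$ be the supremum of the operator norm of $\Lambda F_V$.

**Theorem A (a priori estimates).** *Every solution has the following properties.*

1. $\displaystyle\frac1{\operatorname{Vol}X}\int_X|\mu(\phi)|\le C(r,m)\,\kappa.$
2. *There is a smooth metric $K$ on $E$ with*
$$|\sqrt{-1}\Lambda F_K-\gamma\,\mathrm{Id}|\le C,\qquad C^{-1}|\hat\delta|^{C}K\le H\le C|\hat\delta|^{-C}K,$$
*where $C$ depends only on $X,V,r$.*
3. *For every $\varepsilon>0$,*
$$\sup_{\{|\hat\delta|\ge\varepsilon\}}|\mu(\phi)|+\int_{\{|\hat\delta|\ge\varepsilon\}}|F_H|^2\le C_\varepsilon,$$
*where $C_\varepsilon$ depends only on $X,V,r,\varepsilon$ and the Chern classes of $E$.*

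For example, on a closed surface of genus $g\ge2$, part 1 bounds the total curvature $\int|F_H|$ of every degree zero solution of Hitchin's equations by $C(r)(g-1)$.

**Theorem B (compactness).** *Let $(E_i,\phi_i,H_i)$ be solutions on a fixed smooth bundle, with Chern connections $A_i$ and $t_i=\|\phi_i\|_{L^2}\to\infty$. Put $\rho_i=\phi_i/t_i$. After passing to a subsequence, $\hat\delta_i$ converges to a nonzero holomorphic section. Let $Z$ be its zero set.*

*After passing to a further subsequence, there are a closed set $\Sigma$ of finite $(2n-4)$-dimensional Hausdorff measure (empty if $n=1$), a reflexive Higgs sheaf $(E_\infty,\rho_\infty)$ on $X$, locally free off $\Sigma$ and with $\rho_\infty\ne0$, and a smooth metric $H_\infty$ over $U=X\setminus(Z\cup\Sigma)$, with Chern connection $A_\infty$, such that:*

1. *Modulo unitary gauge, $(A_i,\rho_i)\to(A_\infty,\rho_\infty)$ smoothly on compact subsets of $U$.*
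2. *Locally on $U$, the eigenvalues of $\phi_i$ form clusters of bounded diameter whose mutual distances tend to infinity. The corresponding splittings of $E_i$ converge to an orthogonal parallel splitting of $E_\infty$, and $\rho_\infty$ is scalar on each summand. The blockwise trace-free parts $\psi_i$ of $\phi_i$ converge without rescaling, and $(E_\infty,\psi_\infty,H_\infty)$ solves (1.1) on $U$.*
3. *If $\rho_\infty$ has $r$ distinct eigenvalues somewhere, then $Z$ is its discriminant locus, $\psi_\infty=0$, and $A_\infty$ is Hermitian–Yang–Mills. This always happens for trace-free Higgs fields of rank two.*

This supplies, on Kähler surfaces, the part missing from Taubes' theorem.

**Corollary.** *Let $(A_i,a_i)$ solve $d_Aa=0$, $F_A^+=\frac12[a;a]$ on a fixed $SU(2)$ or $SO(3)$ bundle over a closed Kähler surface, with $\|a_i\|_{L^2}\to\infty$. Modulo gauge, a subsequence of the $A_i$ converges smoothly to an anti-self-dual connection, away from a finite set and the zero set of Taubes' limiting 2-form.*

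No local argument can prove this, since abelian anti-self-dual connections on a ball can have arbitrarily large curvature. It also fails for the massive equation $F_A^+=\frac12[a;a]+\mathsf m a$ considered in [T1, T2]. On a flat torus, take reducible connections whose curvatures are large multiples of $dx_1\wedge dx_2$, and $a=F_A^+/\mathsf m$.

To identify the limit, let $V=L$ be a line bundle, such as $K_X$. Suppose the spectral cover $\{\det(\lambda-\phi)=0\}\subset L$ is reduced, with discriminant $\Delta$ and $Z=\{\Delta=0\}$. A *pairing* is a local nondegenerate holomorphic symmetric bilinear form $b$ on $E$ for which $\phi$ is symmetric.

Call $(E,\phi)$ *self-dual in codimension one* if pairings exist near all points outside an analytic set of codimension at least two. A smooth metric $H$ on $E|_{X\setminus Z}$ is then called *canonical* if:

- $\sqrt{-1}\Lambda F_H=\gamma\,\mathrm{Id}$, and the eigenlines of $\phi$ are orthogonal;
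- relative to a smooth metric on $E$, both $H$ and $H^{-1}$ are $O(|\Delta|^{-N})$ for some $N$;
- near each point outside an analytic set of codimension at least two, $|e|_H^2$ is uniformly comparable to $|b(e,e)|$ for all eigenvectors $e$.

The last condition is independent of $b$, because two pairings differ by an automorphism commuting with $\phi$. At a simple branch point it gives the model $\operatorname{diag}(|z|^{-1/2},|z|^{1/2})$ of [MSWW].

**Theorem C (the limit).** *Let $V$ be a line bundle.*

1. *Suppose $(E,\phi)$ has reduced irreducible spectral cover and is self-dual in codimension one. The second condition is automatic in rank two. Then there is a canonical metric, unique up to scale. The solutions $H_t$ for $(E,t\phi)$, normalized to have its determinant, converge to it smoothly on compact subsets of $X\setminus Z$ as $t\to\infty$.*
2. *In Theorem B, suppose the spectral cover of $\rho_\infty$ is smooth and connected. Then one can take $\Sigma=\emptyset$, the sheaf $E_\infty$ is the direct image of a line bundle on the cover, and $H_\infty$ is canonical.*

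The question for general Riemannian four-manifolds is not settled here. We also do not prove that $\Sigma$ is analytic when $n\ge3$, and we determine the singularities along $Z$ only in the situations of Theorem C.

### Method

We construct a continuous function $\Theta$ of $\phi$, of logarithmic growth, whose Laplacian dominates the first power of $|\mu(\phi)|$. This gives the $L^1$ bound. Donaldson's heat flow, run for unit time while ignoring $\phi$, then produces a metric to which Uhlenbeck's theorem applies.

This use of the heat flow follows Bando and Siu [BS]. The decay of spectral projectors in §4 follows Simpson [S2] and Mochizuki [Mo]. The use of pairings in §6 comes from Li–Mochizuki [LM] and Mochizuki–Szabó [MS].

## 2. Linear algebra

Let $\phi=(\phi_a)$ be $m$ commuting endomorphisms of an $r$-dimensional Hermitian space. Norms are Hilbert–Schmidt, with squares summed over $a$. In this section the positive constants $c,C$ depend only on $r,m$ unless stated otherwise.

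In a suitable orthonormal basis, called a Schur basis, all $\phi_a$ are upper triangular. The diagonal entries are the joint eigenvalues $\lambda_j\in\mathbb C^m$. The strictly upper triangular part has norm $\nu$, where
$$\nu^2=|\phi|^2-\sum_j|\lambda_j|^2.$$

For a nonempty proper subset $I\subset\{1,\dots,r\}$, put $d_I=\min_{j\in I,\,k\notin I}|\lambda_j-\lambda_k|$. If $d_I>0$, let $p_I$ be the spectral projector for the eigenvalues in $I$, and put $q_I=p_I-p_I^*$. Then
$$|p_I|\le C(1+\nu/d_I)^{r-1}.\tag{2.1}$$
To see this, choose a unit linear form $\xi$ with $|\xi(\lambda_j-\lambda_k)|\ge c|\lambda_j-\lambda_k|$ for all $j,k$. Integrate the resolvent of $\xi(\phi)$ over the boundary of the union of the discs of radius $cd_I/3$ about the points $\xi(\lambda_j)$, $j\in I$. The Neumann series about the diagonal part stops after $r$ terms, which gives (2.1).

Suppose the eigenvalues are partitioned into *clusters* $\alpha$, with equal eigenvalues in the same cluster. Let $p_\alpha$ be the projectors, let $\lambda_\alpha$ be the mean eigenvalues, and put
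$$\psi=\phi-\sum_\alpha\lambda_\alpha p_\alpha.$$
A *cut* is a nonempty proper union of clusters.

Choose a rooted spanning tree on the clusters. For an edge $e$ from parent $\alpha$ to child $\beta$, put $g_e=\lambda_\beta-\lambda_\alpha$. Let $I_e$ be the cut formed by $\beta$ and its descendants, and write $p_e,q_e,d_e$ for the associated objects. Then
$$\phi=\lambda_{\rm root}\mathrm{Id}+\sum_eg_ep_e+\psi.\tag{2.2}$$
We always take a tree of minimal total length. Then $|g_e|$ is the least distance between two means on opposite sides of $I_e$.

Since the $p_e$ and $\psi_a$ commute with each other,
$$\begin{gathered}\mu(\phi)-\mu(\psi)=\sum_{e,f}\langle g_e,g_f\rangle[p_e,p_f^*]+\sum_{e,a}\big(g_{e,a}[q_e,\psi_a^*]+\text{adjoint}\big),\\ [p_e,p_f^*]=[q_e,p_f^*]=[q_f,p_e].\end{gathered}\tag{2.3}$$
Thus each term of the first sum can be estimated using the $q$ of the longer edge.

**Lemma 2.1.** *If all $|p_\alpha|\le M_0$, then every cut satisfies*
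$$d_I|q_I|\le C(M_0)\big(|[\phi^*,p_I]|+|\psi||q_I|\big).$$

*Proof.* Drop the index $I$. In the splitting $\operatorname{im}p\oplus(\operatorname{im}p)^\perp$ we have $p=\begin{pmatrix}1&Y\\0&0\end{pmatrix}$ and $|q|=\sqrt2|Y|$. The only nonzero block of $pq(1-p)$ is $(1+YY^*)Y$. Hence
$$|q|\le\sqrt2\sum_{\alpha\subset I,\ \beta\not\subset I}|p_\alpha qp_\beta|.$$
For these pairs, $|\lambda_\alpha-\lambda_\beta|\ge d_I-2|\psi|$ and
$$(\lambda_\alpha-\lambda_\beta)p_\alpha qp_\beta=p_\alpha[\phi-\psi,q]p_\beta.$$
Finally, $|[\phi,q]|=|[\phi^*,p]|$. ∎

**Lemma 2.2.** *There is $M=M(r,m)\ge1$ with the following properties. Call $I$ wide if $d_I>M\nu$.*

1. *If $I$ is wide, then $|p_I|\le C$ and $d_I|q_I|\le C|[\phi^*,p_I]|$.*
2. $c\nu^2\le|\mu(\phi)|\le C\nu^2+C\sum_{I\ \rm wide}d_I^2|q_I|$.
3. *Some endomorphism $v$ of norm one commutes with $\phi$ and satisfies $|[\phi^*,v]|\ge c\nu$.*

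*Proof.* Join $j$ and $k$ when $|\lambda_j-\lambda_k|\le\nu$, and take the connected components as clusters. By (2.1), $|p_\alpha|\le C$. On $\operatorname{im}p_\alpha$, the tuple $\phi-\lambda_\alpha$ has eigenvalues of norm at most $r\nu$, and its strictly triangular part has norm at most $\nu$. Thus $|\psi|\le C\nu$.

Every wide set is a cut, so part 1 follows from Lemma 2.1 if $M$ is large.

Next, $|g_e|\le d_e+C\nu$. So $|g_e|\le Cd_e$ if $I_e$ is wide, and $|g_e|\le C\nu$ otherwise. The upper bound in part 2 now follows from (2.3).

Let $J=\operatorname{diag}(r,r-1,\dots,1)$ in a Schur basis. For an upper triangular tuple $f$, put
$$\tau(f)=\sum_a\langle[J,f_a],\phi_a\rangle=\sum_a\operatorname{tr}\big(J[f_a,\phi_a^*]\big).$$
The first expression gives $\tau(\phi)\ge\nu^2$. The second then gives the lower bound in part 2.

Let $s$ be the maximum of $|[\phi^*,v]|$ over unit $v$ commuting with $\phi$. Apply $\tau$ to (2.2); the scalar term contributes zero. By the second expression, $|\tau(\psi)|\le C\nu s$, and $|\tau(g_ep_e)|\le C\nu s$ when $I_e$ is not wide.

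The strictly triangular part of $p_e$ has norm $|q_e|/\sqrt2$. So when $I_e$ is wide, the first expression and part 1 give
$$|\tau(g_ep_e)|\le C\nu d_e|q_e|\le C\nu s.$$
Therefore $\nu^2\le C\nu s$, which proves part 3. ∎

## 3. A potential for $|\mu(\phi)|$

Fix a solution, and write $\mu=\mu(\phi)$ and $\square=\sqrt{-1}\Lambda\partial\bar\partial$. A holomorphic section $s$ of a Hermitian bundle $W$ satisfies
$$\square|s|^2=|\nabla's|^2-\langle\sqrt{-1}\Lambda F_Ws,s\rangle,\qquad \square\log|s|^2\ge-\frac{\langle\sqrt{-1}\Lambda F_Ws,s\rangle}{|s|^2}.\tag{3.1}$$
On $\operatorname{End}E$, equation (1.1) gives $-\sqrt{-1}\Lambda F=\sum_a[\operatorname{ad}\phi_a,\operatorname{ad}\phi_a^*]$.

We find a potential for each of the two terms in Lemma 2.2(2). The first is the Monge–Ampère exhaustion of an affine quadric (compare [PW]), evaluated on a projector.

**Lemma 3.1.** *Let $p$ be a local holomorphic projector of rank $k\ge1$ commuting with $\phi$. Then $u=\operatorname{arccosh}(|p|^2/k)$ is subharmonic, and where $u>0$,*
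$$\square u\ge\frac{|[\phi^*,p]|^2}{\sqrt{|p|^4-k^2}}.$$

*Proof.* Put $y=|p|^2=k+\frac12|p-p^*|^2$. By (3.1),
$$\square y=|\nabla'p|^2+|[\phi^*,p]|^2.$$
Since $\operatorname{tr}p^2$ is constant, $\langle\nabla'p,p^*\rangle=0$. Hence $\partial y=\langle\nabla'p,\,p-(k/y)p^*\rangle$, and
$$|\partial y|^2\le|\nabla'p|^2\,\frac{y^2-k^2}{y}.$$
Substituting in
$$\square u=(y^2-k^2)^{-1/2}\,\square y-y(y^2-k^2)^{-3/2}|\partial y|^2$$
gives the inequality. A continuous nonnegative function that is subharmonic where it is positive is subharmonic. ∎

Write $u_I$ for this function when $p=p_I$. By Lemma 2.2(1), on an open set where $p_I$ is holomorphic and $I$ is wide,
$$\square u_I\ge c\,d_I^2|q_I|\tag{3.2}$$
as measures.

For the second potential, let $T=\operatorname{ad}\phi:\operatorname{End}E\to\operatorname{End}E\otimes V$, and put
$$\Psi=\log\det(1+T^*T),\qquad\Psi_0=\sum_{j,k}\log(1+|\lambda_j-\lambda_k|^2).$$

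**Lemma 3.2.** *With constants depending only on $r,m$,*
$$0\le\Psi-\Psi_0\le C+C\log(1+\nu),\qquad\square\Psi\ge c\nu^2-C(1+\kappa).$$

*Proof.* The number $e^\Psi$ is the Gram determinant of the vectors $(f,Tf)$, as $f$ runs through an orthonormal basis. In a Schur basis for $T$, the squared distance of each such vector from the span of its predecessors is at least $1+|g|^2$, where $g$ is the corresponding eigenvalue of $T$. This gives $\Psi\ge\Psi_0$.

In a Schur basis for $\phi$, the elementary matrices satisfy $|TE_{jk}|\le|\lambda_j-\lambda_k|+2\nu$. Hadamard's inequality gives the upper bound.

The graph $\Gamma$ of $T$ is a holomorphic subbundle of $\operatorname{End}E\otimes(\mathcal O\oplus V)$. Its determinant has a holomorphic section of squared norm $e^\Psi$. It is invariant under $R_a=\operatorname{ad}\phi_a\otimes1$, because the $\phi_a$ commute. Let $\Pi$ be the orthogonal projection onto $\Gamma$. Since curvature decreases in holomorphic subbundles,
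$$\square\Psi\ge\sum_a\operatorname{tr}\big(\Pi[R_a,R_a^*]\big)-r^2\kappa=\sum_a|(1-\Pi)R_a^*\Pi|^2-r^2\kappa.$$

At a given point take $v$ from Lemma 2.2(3), and put $z_a=[\phi_a^*,v]$. Then $(v,0)$ is a unit vector of $\Gamma$, and $R_a^*(v,0)=(z_a,0)$. If $(e_a)$ is the unitary frame of $V$, the vector $(z_a,-v\otimes e_a)$ is orthogonal to $\Gamma$. Therefore
$$|(1-\Pi)R_a^*(v,0)|^2\ge\frac{|z_a|^4}{1+|z_a|^2}\ge|z_a|^2-1.$$
Sum over $a$. ∎

The functions $u_I$ can blow up where eigenvalues collide. We truncate them by taking a maximum. Write $\log^\pm x=\max(0,\pm\log x)$, and set
$$\ell=\sum_{j,k}\log^+|\lambda_j-\lambda_k|,\qquad P_I=\sum_{j\in I,\,k\notin I}\log^-|\lambda_j-\lambda_k|,\qquad w_I=\max\Big(0,\frac{u_I}{2r}-P_I\Big).$$
Put $w_I=0$ if $d_I=0$. By (2.1),
$$\frac{u_I}{2r}-P_I\le C+\log(1+\nu)-\frac1r\log^-d_I.$$
So $w_I\le C+\log(1+\nu)$, and $w_I$ vanishes near the locus $d_I=0$. It follows that
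$$\Theta=\Psi+\sum_I(\ell+w_I),$$
summed over all nonempty proper $I$, is a continuous function on $X$. It does not depend on the ordering of the eigenvalues.

**Proposition 3.3.** *As distributions on $X$, with constants depending only on $r,m$,*
$$\square\Theta\ge c|\mu|-C(1+\kappa).$$

*Proof.* Outside a proper analytic subset, the number of distinct eigenvalues is constant. There the $\lambda_j$ are locally holomorphic sections of $V$, and any two are identical or nowhere equal. We work there first.

If $d_I\equiv0$, then $\ell+w_I=\ell$. Otherwise
$$\ell+w_I=\max\big(\ell,\ \ell-P_I+u_I/2r\big).$$
Both $\ell$ and $\ell-P_I$ are sums of at most $r^2$ functions of the form $\log^+|g|$ or $\log|g|$, with $g$ a holomorphic section of $V$. By (3.1) and Lemma 3.1, $\square(\ell+w_I)+r^2\kappa$ is a nonnegative measure in both cases.

On the open set $\{d_I>\max(1,M\nu)\}$ we have $w_I=u_I/2r$. By (3.2), the measure is at least $cd_I^2|q_I|$ there. At the remaining points where $I$ is wide, $d_I^2|q_I|\le C$. Summing over $I$ and using Lemmas 3.2 and 2.2(2) proves the inequality outside the analytic subset.

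Proper analytic subsets are removable for bounded subharmonic functions. Since $\Theta$ is continuous, the inequality holds on $X$. ∎

**Proof of Theorem A(1).** Integration shows that the mean of $|\mu|$ is at most $C(1+\kappa)$. Multiply $\omega$ by $s>0$ and the metric of $V$ by $s^{-1}$. We still have a solution, with $\mu,\kappa,\gamma$ divided by $s$. So the original mean is at most $C(s+\kappa)$. Let $s\to0$. ∎

From now on, constants may also depend on $X$ and $V$. In a symmetric algebra, the norm of a product of $r^2$ vectors is comparable to the product of their norms. Thus both $\ell$ and $\Psi_0/2$ equal $\log|\delta|+O(1)$, and
$$\Theta=2^r\log|\delta|+Q+O(1),\qquad Q:=\Psi-\Psi_0+\sum_Iw_I.$$
We have $0\le Q\le C+C\log(1+\nu)$ and $\int\nu^2\le C\int|\mu|\le C$. So the mean of $\Theta$ is at most $2^r\log\sup|\delta|+C$.

Let $G\ge0$ be a Green function for $-\square$. Green's formula and Proposition 3.3 now give
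$$Q(x)+c\int_XG(x,y)|\mu|(y)\,dy\le C-2^r\log|\hat\delta(x)|.\tag{3.3}$$

**Proof of Theorem A(2).** Consider Donaldson's flow on the holomorphic bundle $E$:
$$K_t^{-1}\partial_tK_t=-(\sqrt{-1}\Lambda F_{K_t}-\gamma\,\mathrm{Id}),\qquad K_0=H.$$
It exists for all time, with no stability assumption. The function $e_t=|\sqrt{-1}\Lambda F_{K_t}-\gamma\,\mathrm{Id}|_{K_t}$ satisfies $(\partial_t-\square)e_t\le0$ weakly [D, S1]. Since $e_0=|\mu|$,
$$e_t(x)\le\int_Xk_t(x,y)|\mu|(y)\,dy,$$
where $k_t$ is the heat kernel.

Put $K=K_1$. Part 1 gives $e_1\le C$. The distance between two metrics is at most the length of a path joining them, so $|\log(K^{-1}H)|\le\int_0^1e_t\,dt$. As $\int_0^1k_t\,dt\le G+C$, part 1 and (3.3) give
$$|\log(K^{-1}H)|\le C-C\log|\hat\delta|,\qquad\int_X|\log(K^{-1}H)|\le C.\tag{3.4}$$
The first inequality is the required comparison. ∎

We also record that
$$\sup|\phi|_H+\sup|\phi|_K\le C\|\phi\|_{L^2(H)}.\tag{3.5}$$
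Indeed, (3.1) gives $\square\log|\phi|^2\ge-C$ for both metrics. For $H$ this uses $\langle[\mu,\phi],\phi\rangle=\sum_{a,b}|[\phi_a^*,\phi_b]|^2\ge0$. So the supremum of $\log|\phi|$ is at most its mean plus $C$. Jensen's inequality and (3.4) bound both means by $\log\|\phi\|_{L^2(H)}+C$.

## 4. Estimates where $\hat\delta$ is not small

Fix $\varepsilon>0$; constants may now depend on it. Use finitely many coordinate charts with holomorphic trivializations of $V$ whose flat norms are within a factor two of the given norm. In this section, differences of eigenvalues are measured in the flat norms.

**Proposition 4.1.** *If $|\hat\delta(x)|\ge\varepsilon$, then on a ball $B$ about $x$ of radius $c$ the eigenvalues split into clusters, with $p_\alpha,\lambda_\alpha,\psi$ holomorphic, such that:*

(a) $|p_\alpha|+|\psi|\le C$.

(b) *For $\alpha\ne\beta$ and $y,y'\in B$, we have $1\le|\lambda_\alpha-\lambda_\beta|(y)\le C|\lambda_\alpha-\lambda_\beta|(y')^2$.*

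(c) *Every cut satisfies $|q_I|\le Ce^{-c\sqrt{D_I}}$, where $D_I=\min_{\alpha\subset I,\,\beta\not\subset I}|\lambda_\alpha-\lambda_\beta|(x)$.*

The gaps between different pairs of clusters need not be comparable to each other.

*Proof.* We shrink $B$ several times, always by a uniform factor.

*The clusters.* The sections $\hat\delta$ lie in a bounded subset of a finite-dimensional space, so they are equicontinuous. We may assume $|\hat\delta|\ge\varepsilon/2$ on $B$. Multiplication of linear forms,
$$\operatorname{Sym}^{r^2}(\mathbb P^m)\to\mathbb P(\operatorname{Sym}^{r^2}\mathbb C^{m+1}),$$
is a continuous injection of a compact space. So the unordered collection of points $[1:\lambda_j-\lambda_k]$ is also equicontinuous on $B$.

Choose $R\in[1,101^{r^2}]$ such that no $|\lambda_j-\lambda_k|(x)$ lies in $[R,100R]$. On a smaller ball, none lies in $[2R,50R]$. There $|\lambda_j-\lambda_k|<2R$ is an equivalence relation. Its classes stay separated, so they define clusters with holomorphic projectors. Their means are at least $46R$ apart.

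(a) By (3.3), $Q\le C$ on $B$. For a cut we have $w_I=u_I/2r\le Q$, so the $p_\alpha$ are bounded.

Replace $H$ at a point by the uniformly equivalent metric $\sum_\alpha H(p_\alpha\cdot,p_\alpha\cdot)$. This changes $\Psi$ by a bounded amount. It also makes $T$ an orthogonal direct sum over the blocks $\operatorname{Hom}(\operatorname{im}p_\beta,\operatorname{im}p_\alpha)$. By the Gram determinant argument of Lemma 3.2, each block contributes nonnegatively to $\Psi-\Psi_0$. So each contribution is bounded.

On a diagonal block the eigenvalues of $T$ are bounded, hence so is $T$. This bounds the trace-free part of $\phi$ on $\operatorname{im}p_\alpha$, and therefore $\psi$.

(b) The functions $v_{\alpha\beta}=\log|\lambda_\alpha-\lambda_\beta|$ are positive and plurisubharmonic. With $r_\alpha=\operatorname{rank}p_\alpha$,
$$\sum_{\alpha\ne\beta}r_\alpha r_\beta v_{\alpha\beta}=\log\sup_X|\delta|+O(1)\quad\text{on }\overline B.$$
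Let $h_{\alpha\beta}\ge v_{\alpha\beta}$ be the Euclidean harmonic function with the same boundary values. By the maximum principle, the same formula holds for the $h_{\alpha\beta}$. Hence $0\le h_{\alpha\beta}-v_{\alpha\beta}\le C$. On a smaller ball, Harnack's inequality gives $h_{\alpha\beta}(y)\le2h_{\alpha\beta}(y')$, which proves (b).

(c) We may assume $D_I$ is large. By (b), $d_I\ge c\sqrt{D_I}$ on $B$. Part (a) and Lemma 2.1 give $|[\phi^*,p_I]|\ge c\sqrt{D_I}|q_I|$. The function $u_I$ is bounded and comparable to $|q_I|$. So Lemma 3.1 gives $\square u_I\ge cD_Iu_I$ where $u_I>0$.

Let $s$ be the radius of $B$. For a small uniform $\eta>0$, the function
$$C\exp\big(\eta\sqrt{D_I}\,(|z-x|^2-s^2)\big)$$
is a supersolution and dominates $u_I$ on $\partial B$. The maximum principle proves (c) on the ball of radius $s/2$. ∎

**Proof of Theorem A(3).** Use a minimal tree at $x$ throughout $B$, and put $D_e=D_{I_e}=|g_e(x)|$. By (b), $|g_e|\le CD_e^2$ on $B$. Then (2.3) gives
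$$|\mu|\le C+C\sum_eD_e^4e^{-c\sqrt{D_e}}\le C.$$
This proves the pointwise bound, and the whole statement if $n=1$.

For $n\ge2$, a Chern curvature satisfies
$$|F|^2\,d\mathrm{vol}=\operatorname{tr}(F\wedge F)\wedge\frac{\omega^{n-2}}{(n-2)!}+|\Lambda F|^2\,d\mathrm{vol}.\tag{4.1}$$
Thus $\int|F_K|^2\le C$, where $C$ now also depends on the Chern classes.

Put $h=K^{-1}H$ and $a=h^{-1}\partial_Kh$, so that $F_H=F_K+\bar\partial a$. On $\{|\hat\delta|\ge\varepsilon/4\}$, the two metrics are uniformly equivalent and both have bounded $\Lambda F$. There
$$\square\operatorname{tr}h=|h^{-1/2}\partial_Kh|_K^2-\operatorname{tr}\big(h\sqrt{-1}\Lambda(F_H-F_K)\big)\ge c|a|^2-C.$$
Cutoff functions of $|\hat\delta|^2$ have uniformly bounded derivatives. Integrating against one bounds $a$ in $L^2$ on $\{|\hat\delta|\ge\varepsilon/2\}$.

Take such a cutoff $\eta$, supported in this last set and equal to one on $\{|\hat\delta|\ge\varepsilon\}$. The Bianchi identity gives
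$$\operatorname{tr}(F_H\wedge F_H)-\operatorname{tr}(F_K\wedge F_K)=\bar\partial\operatorname{tr}\big(a\wedge(F_H+F_K)\big).$$
By (4.1) and Stokes' theorem,
$$\int\eta^2|F_H|^2\le C+C\int\eta|a|\big(|F_H|+|F_K|\big).$$
The Cauchy–Schwarz inequality finishes the proof. ∎

## 5. Compactness

We use three known results.

**(U)** A sequence of integrable unitary connections on a fixed bundle over $X$, with $\Lambda F$ uniformly bounded, has a subsequence converging modulo gauge, weakly in $W^{1,p}_{\rm loc}$, outside a closed set of finite $(2n-4)$-dimensional Hausdorff measure. Here $p>2n$ is fixed, and the set is empty if $n=1$. This is Uhlenbeck's theorem; see [UY, Theorem 5.2] and [SW, Theorem 2.2]. Near each point of convergence there are then holomorphic frames in which the metrics and their inverses are bounded in $W^{2,p}$; see [DW, §2].

**(BS1)** If a Hermitian metric $H$ on a trivial holomorphic bundle over a ball has $H$, $H^{-1}$ and $\Lambda F_H$ bounded, then it satisfies interior $C^{1,\alpha}$ estimates, for $\alpha<1$, depending only on these bounds and the ball [BS, Proposition 1].

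**(BS2)** A Hermitian holomorphic bundle with square-integrable curvature, defined outside a closed set of finite $(2n-4)$-dimensional Hausdorff measure, extends as a reflexive sheaf [BS, Theorem 2].

**Proof of Theorem B.** We pass to subsequences freely, diagonalizing over countable covers by balls. The $\hat\delta_i$ lie on the unit sphere of a finite-dimensional space, so they subconverge to a nonzero section.

*Step 1: the limiting sheaf.* Apply (U) to the metrics $K_i$ of Theorem A, and call the exceptional set $\Sigma$. In the resulting holomorphic frames, the transition functions and their inverses are bounded. By (3.5), so are the matrices of $\rho_i$. Montel's theorem gives a limiting Higgs bundle $(E_\infty,\rho_\infty)$ on $X\setminus\Sigma$.

The limit of the $K_i$ has square-integrable curvature, by (4.1) and weak lower semicontinuity. Smoothing it with summable local $W^{2,p}$ errors preserves this property. By (BS2), $E_\infty$ extends to a reflexive sheaf on $X$.

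Holomorphic functions extend across closed sets of zero $(2n-2)$-dimensional measure (Shiffman's form of Hartogs' theorem). Together with reflexivity, this extends $\rho_\infty$ to $X$.

*Step 2: the clusters.* Let $x\in U$. For large $i$, Proposition 4.1 applies on a fixed ball about $x$. We may assume that the ranks of the clusters are constant, and that each $|\lambda_\alpha-\lambda_\beta|(x)$ is bounded or tends to infinity. By (b), the same alternative holds uniformly on the ball.

Merge the clusters that stay at bounded distance. The means change by bounded amounts, so (a)–(c) persist, with constants depending on the sequence. Now $D_I\to\infty$ for every cut. The merged clusters consist exactly of the eigenvalues at bounded distance from each other. So they, and the fields $\psi_i$, agree on overlapping balls for large $i$.

*Step 3: the metrics.* By Theorem A, the matrices $H_i$, $H_i^{-1}$ and $\Lambda F_{H_i}$ are locally bounded on $U$ in the frames of Step 1. By (BS1), $H_i$ is locally bounded in $C^{1,1/2}$.

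The matrices $p_\alpha$ and $\psi_i$ are holomorphic and bounded, so all their derivatives are locally bounded. Likewise, all derivatives of $g_e$ are $O(D_e^2)$.

Suppose $H_i$ is locally bounded in $C^{k,1/2}$, with $k\ge1$. Then so is $q_e=p_e-H_i^{-1}\bar p_e^{\,T}H_i$. Interpolating with (c) gives
$$\|q_e\|_{C^k}\le C_ke^{-c_k\sqrt{D_e}}.$$
By (2.3), it follows that
$$\mu(\phi_i)-\mu(\psi_i)\to0\quad\text{in }C^k_{\rm loc}.\tag{5.1}$$
In particular $\mu(\phi_i)$ is locally bounded in $C^k$.

Equation (1.1) expresses $\square H_i$ as $H_i(\mu(\phi_i)-\gamma)$ plus a term quadratic in the first derivatives of $H_i$. Schauder estimates therefore bound $H_i$ locally in $C^{k+1,1/2}$. By induction, $H_i$, $\rho_i$, $p_\alpha$ and $\psi_i$ subconverge smoothly. Orthonormalizing the frames and patching gives convergence modulo unitary gauge.

*Step 4: properties of the limit.* By (c), the limiting projectors are self-adjoint. They are also holomorphic, hence parallel. By (5.1), $(E_\infty,\psi_\infty,H_\infty)$ solves (1.1).

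Since $\psi_i/t_i\to0$, the field $\rho_\infty$ is scalar on each summand. By (3.5) and dominated convergence, it has $L^2$ norm one. This proves parts 1 and 2.

The characteristic polynomials of $\rho_i$ converge on all of $X$, since they lie in a finite-dimensional space. If $\rho_\infty$ has generically distinct eigenvalues, the clusters are singletons, so $\psi_\infty=0$. Moreover,
$$t_i^{-r(r-1)}\delta_i\longrightarrow(1,0)^r\prod_{j\ne k}\big(0,\lambda_j(\rho_\infty)-\lambda_k(\rho_\infty)\big)\not\equiv0.$$
This identifies $Z$ with the discriminant locus. Finally, a nonzero trace-free diagonalizable field of rank two has distinct eigenvalues. ∎

**Proof of the Corollary.** On a closed Kähler surface, decompose $a$ into a $(2,0)$ part $\phi$, its conjugate, and $u\,\omega$. By [Ma, Chapter 7], $u$ is parallel and commutes with $\phi$, and $(A,\phi)$ solves the holomorphic equations with $V=K_X$, up to a constant normalization.

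If $u\ne0$, then $a$ takes values in the line spanned by $u$, so $A$ is anti-self-dual. If this happens infinitely often, Uhlenbeck's theorem for anti-self-dual connections applies.

Otherwise, apply Theorem B to the complexified adjoint bundle. The limiting Higgs field is nonzero and normal, with eigenvalues $0,\pm\lambda$. So part 3 applies, and $Z=\{\lambda=0\}$ is the zero set of Taubes' form. The set $\Sigma$ is finite.

On $U$, all covariant derivatives of $F_{A_i}$ are locally bounded, and $F_{A_i}^+\to0$. This gives the asserted convergence modulo the original gauge group. ∎

## 6. Identification of the limit

In this section $V=L$ is a line bundle. A reduced spectral cover $S$ is irreducible exactly when its part $S^\circ$ over $X\setminus Z$ is connected.

**Lemma 6.1.** *If $S$ is reduced and irreducible, any two canonical metrics are proportional.*

*Proof.* The logarithm of their ratio on the eigenlines is a harmonic function $u$ on $S^\circ$. Let $v$ be its maximum over the fibres. Then $v$ is subharmonic on $X\setminus Z$, and $|v|\le C-N\log|\Delta|$ for some $N$.

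The function $v$ is locally bounded outside an analytic set $Y$ of codimension at least two. So it extends subharmonically to $X\setminus Y$.

The function $v+N\log|\Delta|$ is bounded above, and its Laplacian is bounded below on $X\setminus Z$. The lower bound therefore holds distributionally on $X$. By the Poincaré–Lelong formula, $\square v$ is a measure satisfying
$$\square v\ge-C\big(d\mathrm{vol}+\mathcal H^{2n-2}|_Z\big).$$
The right side gives no mass to $Y$. Hence $\square v\ge0$ on $X$, and $v$ is constant. So $u$ attains its maximum on the connected manifold $S^\circ$ and is constant. ∎

Say that Higgs bundles $(E_i,\theta_i)$ *converge on $X$* to $(E,\theta)$ if they have holomorphic frames, over a fixed finite cover, in which the transition functions and Higgs fields converge.

**Proposition 6.2.** *Let $(E_i,\theta_i)$ converge on $X$ to $(E,\theta)$, whose spectral cover is reduced and irreducible. Suppose that, near each point outside an analytic set of codimension at least two, there are pairings $b_i$ converging to a pairing $b$. Let $H_i$ solve (1.1) for $(E_i,s_i\theta_i)$, with $s_i\to\infty$. Then, after rescaling by constants, a subsequence of the $H_i$ converges in these frames, smoothly on compact subsets of $X\setminus Z$, to a canonical metric.*

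*Proof.* Since $\int\nu^2\le C$ for all solutions,
$$\|\theta_i\|_{L^2(H_i)}^2=\int_X\sum_j|\lambda_j(\theta_i)|^2+O(s_i^{-2}).$$
This has a positive limit. So §5 applies with $\theta_i$ in place of $\rho_i$, giving a limit $(E_\infty,\theta_\infty)$ outside a set $\Sigma$.

Choose metrics $K_i^0$ that converge smoothly on $X$ in the given frames. The function $\log(\det K_i/\det K_i^0)$ has bounded Laplacian, hence bounded oscillation. Rescale $H_i$ and $K_i$ so that it is bounded.

Let $m_i$ be the supremum norm of the identity map $(E_i,K_i^0)\to(E_i,K_i)$, and put $f_i=\mathrm{Id}/m_i$. By (3.1), $\square\log|f_i|\ge-C$. Since $\sup|f_i|=1$, it follows that $\int\log|f_i|\ge-C$.

By Montel's theorem and Fatou's lemma, $f_i$ subconverges on $X\setminus\Sigma$ to a nonzero holomorphic map $f:E\to E_\infty$ intertwining the Higgs fields. The cover $S^\circ$ remains connected after removing the preimage of $\Sigma$. So $f$ is generically nonzero on every eigenline, and $\det f\not\equiv0$.

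But $|\det f_i|$ is comparable to $m_i^{-r}$. Hence $m_i$ is bounded. As the determinants are comparable, $K_i$ and $K_i^0$ are uniformly equivalent on all of $X$.

Steps 2–4 of §5 now apply in the given frames, with $\Sigma=\emptyset$. The limit $H_\infty$ is Hermitian–Einstein and has orthogonal eigenlines. Theorem A(2) gives the growth condition.

It remains to compare $H_\infty$ with $b$. View $b_i$ as a holomorphic isomorphism $E_i\to E_i^*$ intertwining $\theta_i$ and its transpose. The dual metric solves (1.1) for the transposed Higgs field, with constant $-\gamma$. In (3.1), the Higgs term for an intertwining map is nonnegative. Therefore
$$\square\log|b_i|_{H_i}^2\ge-2|\gamma|.$$
Also $\log|b_i|_{H_i}\le C+C|\log(K_i^{-1}H_i)|$, and the right side is bounded in $L^1$ by (3.4). The mean value inequality bounds $|b_i|_{H_i}$ on smaller balls, including balls that meet $Z$. The same argument applies to $b_i^{-1}$.

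In the limit, the eigenlines are orthogonal for both $H_\infty$ and $b$. So these two bounds say that $|e|^2_{H_\infty}$ is comparable to $|b(e,e)|$ for eigenvectors $e$. ∎

Pairings exist wherever the Higgs field has a cyclic vector. Indeed, after trivializing $L$ we then have $E\cong\mathcal O[\lambda]/(\chi)$ locally, where $\chi$ is the characteristic polynomial. The formula
$$b(f,g)=\text{the coefficient of }\lambda^{r-1}\text{ in }fg\bmod\chi\tag{6.1}$$
defines a pairing that depends continuously on $\chi$.

**Proof of Theorem C(1).** Irreducibility implies that $E$ has no $\phi$-invariant subsheaf of intermediate rank. So $(E,t\phi)$ is stable. By the Hitchin–Kobayashi correspondence [AG], it has a solution $H_t$, unique up to scale. The determinants are Hermitian–Einstein metrics on $\det E$, so we can normalize them to be equal.

Apply Proposition 6.2 to the constant sequence $(E,\phi)$. Every sequence $t\to\infty$ has a subsequence along which $H_t$ converges to a canonical metric with this determinant. The rescaling constants can be omitted because the determinant is fixed. By Lemma 6.1 the limit is unique, so the whole family converges.

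In rank two, divide the trace-free part of $\phi$ by a local equation of its divisor of zeros. The quotient vanishes only in codimension at least two. Wherever it is nonzero it has a cyclic vector, and its pairing (6.1) is also a pairing for $\phi$. ∎

**Proof of Theorem C(2).** For large $i$, the spectral covers $\pi_i:S_i\to X$ of $\rho_i$ are smooth and converge smoothly to that of $\rho_\infty$. For a small fixed $\eta>0$, the form $\pi^*\omega+\eta\sqrt{-1}\partial\bar\partial|\lambda|^2$ on the total space of $L$ restricts to converging Kähler forms $\omega_i$ in the classes $\pi_i^*[\omega]$.

By the spectral correspondence, $E_i=\pi_{i*}M_i$ for a rank one sheaf $M_i$. It is Cohen–Macaulay because $E_i$ is locally free. As $S_i$ is smooth, $M_i$ is a line bundle. Grothendieck–Riemann–Roch gives
$$\operatorname{ch}(E_i)=\pi_{i*}\operatorname{ch}(M_i)\cdot\operatorname{td}(L)/\operatorname{td}(L^r).$$
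Thus $c_1(M_i)[\omega_i]^{n-1}$ and, if $n\ge2$, $c_1(M_i)^2[\omega_i]^{n-2}$ are independent of $i$.

Give $M_i$ its Hermitian–Einstein metric. Its curvature is harmonic and bounded in $L^2$, by (4.1) if $n\ge2$ and directly if $n=1$. So it is bounded in every $C^k$. Solving for local potentials of the curvature gives holomorphic generators $e$ of $M_i$, with norms bounded above and below, over the preimages of a fixed finite cover of $X$ by small balls. Their transition functions subconverge.

In the frames $e,\rho_ie,\dots,\rho_i^{r-1}e$, the Higgs bundles $(E_i,\rho_i)$ therefore converge on $X$ to the direct image of a line bundle. The pairings (6.1) converge as well. Proposition 6.2 now gives smooth convergence on all of $X\setminus Z$ to the canonical metric. ∎
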